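# Factor Two for Matching Size and Vertex Cover in Random-Order Streams

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a one-pass algorithm that estimates both the maximum matching size and the minimum vertex cover size of an arbitrary graph within a factor $2+\varepsilon$. It uses $O_\varepsilon(\log^2 n)$ bits when the edges arrive in random order. The best previous factor for matching size in polylogarithmic space was $2^{28}$. We also show that a factor $2-\varepsilon$ for vertex cover requires $\Omega(\varepsilon\sqrt n)$ bits. Hence the approximation threshold of vertex cover in polylogarithmic space is exactly two.

## 1. Introduction

The $m$ edges of a simple graph $G$ on $n$ vertices arrive once each, in uniformly random order. Let $\nu(G)$ be the maximum size of a matching and $\tau(G)$ the minimum size of a vertex cover, so that $\nu\le\tau\le2\nu$. A greedy matching estimates both within a factor two in $O(n\log n)$ bits. How close can one get in polylogarithmic space?

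The known results for $\nu$ on general graphs are as follows.

| Source | Factor | Bits |
|---|---|---|
| Kapralov, Khanna, Sudan, 2014 [2] | $\operatorname{polylog} n$ | $\operatorname{polylog} n$ |
| Kapralov, Mitrović, Norouzi-Fard, Tardos, 2020 [3] | $O(\log^2 n)$ | $O(\log^2 n)$ |
| Farhadi, Hajiaghayi, Monemizadeh, November 2026 [4] | $2^{28}$ | $O(\log^2 n)$ |
| **This paper, for both $\nu$ and $\tau$** | $2+\varepsilon$ | $O_\varepsilon(\log^2 n)$ |

**Theorem 1.** For every $\varepsilon\in(0,1)$ there is a one-pass algorithm with the following guarantee. Given $n$ and a random-order stream of any simple $n$-vertex graph $G$, it outputs a number $Z$ such that, with probability at least $9/10$,
$$\tau(G)\le Z\le(2+\varepsilon)\,\nu(G).$$
It uses $2^{\operatorname{poly}(1/\varepsilon)}\log^2 n$ bits and does not need to know $m$.

Since $\nu\le\tau$, this one number approximates both parameters within $2+\varepsilon$. The proof uses the algorithm of [4] once, as a black box, to save a logarithmic factor in space. We also prove the theorem without [4], with $\log^3 n$ in place of $\log^2 n$.

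**Theorem 2.** Fix $\varepsilon\in(0,1)$ and let $n$ be large. Suppose a one-pass algorithm, on the random-order stream of every simple $n$-vertex graph, outputs a number in $[\tau,(2-\varepsilon)\tau]$ with probability at least $2/3$. Then it uses $\Omega(\varepsilon\sqrt n)$ bits.

Theorem 1 is the main contribution. Theorem 2 adapts the Max-Cut instances of Kapralov, Khanna and Sudan [5]. We do not claim that two is optimal for matching size.

### Approach and credit

Our starting point is the idea of Czumaj, Fichtenberger, Peng and Sohler [1]. They emulate a local algorithm on a graph of unbounded degree by growing discs of bounded depth and width around random roots as the edges arrive. Such discs find witnesses, which suffices for one-sided property testing. For estimating a matching, however, a disc can fill up with irrelevant edges. We therefore let the discs evict neighbors that fail a recursive *survival test*.

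The test defines a fractional matching that pays for the vertices that fail it. The vertices that often pass span a sparse graph. On that graph we evaluate the greedy matching in *reverse* stream order, whose dependencies point forward in time and can be collected in a disc.

The analysis of the test does not compare the stream with independent samples, as [2, 3, 4] do. It uses the fact that the probability of a sequence of edges is unchanged by rearranging it. In particular, a reversal argument (Lemma 8) bounds the cost of the whole recursion with no loss from its depth.

Several ingredients have precedents:

- Recursive vertex tests appear in [2, 3, 4].
- Local evaluation of greedy matching is due to Nguyen and Onak [6].
- Lemma 8 is in the spirit of the query-path counting of Yoshida, Yamamoto and Ito [7] and Behnezhad [8].
- Lemma 13 is related to the truncation of the Gale–Shapley algorithm in [9].
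- Hashing vertices into buckets is standard; see [10].

Apart from [4], we use two classical theorems.

* **Edmonds [11].** If $z$ is a fractional matching of $G$ and $z(E(U))\le(|U|-1)/2$ for every odd vertex set $U$, then the total weight of $z$ is at most $\nu(G)$.
* **Hypercontractivity [14, Chapter 9].** A polynomial $\psi$ of degree at most two on the uniform cube $\{\pm1\}^n$ satisfies $\|\psi\|_t\le(t-1)\|\psi\|_2$ for $t\ge2$.

Constants in $O(\cdot)$ are absolute, and $a_+=\max(a,0)$. For an edge vector $z$, we write $|z|$ for its total weight and $z(v)$ for its weight at the vertex $v$.

## 2. Preliminaries

Through Section 4, fix a map from $V(G)$ to a set $V$ of size $h$. It turns $G$ into a multigraph $H$ on $V$ with the same edge set. An edge whose ends are identified is *blank*: it occupies a stream position but is incident to no vertex. Matchings and fractional matchings of $H$ are also matchings and fractional matchings of $G$.

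An *arc* $e:v\to u$ is a non-blank edge with an orientation. Each non-blank edge gives two arcs.

### Words

A *word* is a finite sequence of edges. Let $\pi(w)$ be the probability that the stream begins with $w$. It equals $1/(m(m-1)\cdots(m-|w|+1))$ if the letters of $w$ are distinct, and $0$ otherwise. For sets of words, put
$$\pi(W_1,\dots,W_a)=\sum_{w_1\in W_1,\dots,w_a\in W_a}\pi(w_1\cdots w_a).$$
We use two facts.

* **(E1)** This expression is symmetric in $W_1,\dots,W_a$. Moreover, $\pi(w_1\cdots w_a)$ is the probability that $w_1,\dots,w_a$ occupy any prescribed disjoint intervals of the stream of the appropriate lengths.
* **(E2)** If $W$ is prefix-free, then $\pi(\dots,W)\le\pi(\dots)$. If, in addition, every word of $W$ has a prefix in $W'$, then $\pi(\dots,W)\le\pi(\dots,W')$.

Fact (E2) holds because, for a fixed word $z$, the events "the stream begins with $zw$" are disjoint for $w\in W$.

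### Three elementary lemmas

**Lemma 3** (Erdős–Gallai [12]). Every multigraph with cover number $\tau$ has an induced subgraph with cover number $\tau$ and at most $2\tau$ vertices.

*Proof.* Take a smallest induced subgraph $G'$ with cover number $\tau$, and let $I$ be the complement of a minimum cover of $G'$. Suppose $|I|>\tau$. Choose a minimal $J\subseteq I$ with $|N(J)|<|J|$, and a vertex $z\in J$.

By Hall's theorem, $J-z$ can be matched into $N(J)$. So a minimum cover of $G'-z$ has at least $|J|-1\ge|N(J)|$ vertices in $J\cup N(J)$. Replacing them by $N(J)$ gives a cover of $G'$ that is no larger. Thus $\tau(G'-z)=\tau$, a contradiction. ∎

**Lemma 4.** Obtain $H'$ from $H$ by deleting a uniformly random edge set of a fixed size at most $\beta m$. Then
$$\mathbb E[\tau(H)-\tau(H')]=O(\beta^{1/3})\,\tau(H).$$

*Proof.* Put $\tau=\tau(H)$, $\gamma=\beta^{1/3}$ and $a=\lceil\gamma\tau\rceil$. We may assume $\tau\ge1$ and $0<e^2\gamma\le1$. Let $U$ be the vertex set from Lemma 3, and let $C$ be a minimum cover of $H'$.

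If $H[U\setminus C]$ has no matching of size $a$, then $\tau\le|C|+2(a-1)\le|C|+2\gamma\tau$. Otherwise, some $2a$-subset of $U$ has a perfect matching in $H$ and loses all its edges. This has probability at most
$$\binom{2\tau}{2a}\beta^a\le(e^2\beta/\gamma^2)^a\le e^2\gamma.\qquad∎$$

**Lemma 5.** Let $4N\le m$, and let $f$ map words of length $N$ to $[0,1]$. If $B,B'$ are the contents of two disjoint stream intervals of length $N$, then $\operatorname{Cov}(f(B),f(B'))\le N/m$.

*Proof.* For a set $Y$ of $y>N$ edges, let $\mu(Y)$ be the mean of $f$ on an ordered sample of $N$ distinct edges of $Y$. Put $a_e=\mathbb E[f\mid e\text{ is sampled}]-\mu(Y)$. Then $\sum_{e\in Y}a_e=0$.

Let $\sigma^2$ be the average of $a_e^2$, and let $\Lambda$ be the sum of $a_e$ over the sample. We have $\mathbb E[(f-\mu(Y))\Lambda]=N\sigma^2$ and $\mathbb E\Lambda^2\le N\sigma^2$. By Cauchy–Schwarz, $N\sigma^2\le\operatorname{Var}f\le1/4$. Also,
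$$\mu(Y-e)-\mu(Y)=-\frac{Na_e}{y-N}.$$

Let $Y_i$ be the set of edges remaining after the first $i$ letters of $B$ are removed. Then $\mu(Y_0),\dots,\mu(Y_N)$ is a martingale whose increments have mean square at most $N/(4(m-2N)^2)\le N/m^2$. Hence $\operatorname{Var}\mu(Y_N)\le N^2/m^2$. Since $\mathbb E[f(B')\mid B]=\mu(Y_N)$, Cauchy–Schwarz finishes the proof. ∎

## 3. The survival test

Let $1/\xi$ be a sufficiently large integer, assume $m\ge2\xi^{-6}$, and set
$$T=\lfloor\xi^6m\rfloor,\qquad N=T/\xi,\qquad \varphi(j)=\lceil j/(1+\xi)\rceil\le j.$$
All calls of the following deterministic procedure share one reading position in the stream.

> **Alive$(v,t)$.** For rounds $j=0,\dots,t-1$:
> 1. Read the next edge.
> 2. If it gives an arc $v\to u$, call Alive$(u,\varphi(j))$. If that call returns true, return false.
>
> After all $t$ rounds, return true.

A call made in round $j$ has only round numbers below $j/(1+\xi)$. So Alive$(v,T)$ has recursion depth $O(\xi^{-1}\log m)$.

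We use the following sets of words.

* $\mathrm{Kill}_v(j)$ consists of the words that form a complete round $j$ at $v$ ending in "return false". The words forming all other complete rounds $j$ at $v$ make up $\mathrm{Miss}_v(j)$.
* $S_v(t)=\mathrm{Miss}_v(0)\cdots\mathrm{Miss}_v(t-1)$ consists of the words read by runs of Alive$(v,t)$ that return true. The factorization into rounds is unique. Write $S_v=S_v(T)$.
* $Q_v$ consists of the words $ew$ with $e:v\to u$ and $w\in S_u$.
* $U_v$ consists of the words after which Alive$(v,T)$ is about to read another letter. It includes the empty word.

All these sets except $U_v$ are prefix-free. For $t'\le t$, each word of $S_v(t)$ has a prefix in $S_v(t')$. Note that $\mathrm{Kill}_v(j)$ consists of the words $ew$ with $e:v\to u$ and $w\in S_u(\varphi(j))$.

Let $d_v$ be the probability that Alive$(v,T)$, started at the beginning of the stream, returns false. A run that needs more edges than the stream contains returns nothing. Thus
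$$d_v=\sum_{j<T}\ \sum_{e:v\to u}\pi\big(S_v(j),e,S_u(\varphi(j))\big).\tag{1}$$
Put $X=\sum_vd_v$. For each non-blank edge $e$ with ends $u,v$, define
$$x_e=\sum_{j<T}\pi\big(S_v(j),e,S_u(j)\big).$$
By (E1), this does not depend on the order of the ends. Blank edges get weight zero.

**Lemma 6.** We have $x_e\le\xi^6$, $x(v)\le d_v$, and $X\le2(1+\xi)|x|$. In particular, $x$ is a fractional matching and $X\le\min(h,8\nu(G))$.

*Proof.* By (E2), each term of $x_e$ is at most $\pi(e)=1/m$. Comparing with (1) and using $\varphi(j)\le j$ gives $x(v)\le d_v$.

Let $W(j)=\sum_{e=uv}\pi(S_v(j),e,S_u(j))$. By (E2), $W$ is nonincreasing and $X\le2\sum_{j<T}W(\varphi(j))$. For each $i\ge1$, at most $(1+\xi)i$ integers $j\ge0$ satisfy $\varphi(j)<i$. On $\{0,\dots,T-1\}$, the function $W$ is a nonnegative combination of the indicators $\mathbf 1[j<i]$ with $1\le i\le T$. Therefore
$$\sum_{j<T}W(\varphi(j))\le(1+\xi)\sum_{j<T}W(j)=(1+\xi)|x|.$$
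Finally, $d_v\le1$ and $|x|\le\tau(G)\le2\nu(G)$. ∎

The next lemma says that surviving vertices have few surviving neighbors.

**Lemma 7.** We have $\pi(S_v,Q_v)\le d_v/T$ and $\pi(S_v,Q_v,Q_v)\le d_v/\binom T2$.

*Proof.* Run all $T$ rounds at $v$, ignoring "return false" at the top level only. For a nonempty set $J$ of rounds, consider the event that all rounds finish and exactly those in $J$ kill $v$. By (E1), its probability is
$$\pi\big((\mathrm{Miss}_v(j))_{j\notin J},(\mathrm{Kill}_v(j))_{j\in J}\big).$$
Append the arguments $\mathrm{Miss}_v(j)$ for $j\in J$, and replace each $\mathrm{Kill}_v(j)$ by $Q_v$. By (E2), this cannot increase the value. So the probability is at least $\pi(S_v,Q_v,\dots,Q_v)$, with $|J|$ copies of $Q_v$.

These events are disjoint, and each implies that Alive$(v,T)$ returns false. Sum over all $J$ of size one, or of size two. ∎

We now bound the cost of the recursion. A *chain of height $t$* consists of

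* a walk $v_0,\dots,v_\ell$ with $\ell\ge1$ and arcs $e_i:v_{i-1}\to v_i$;
* integers $t=j_0>j_1>\dots>j_\ell\ge0$;
* words $w_i\in S_{v_i}(j_i)$.

Its *weight* is $\pi(w_0e_1w_1\cdots e_\ell w_\ell)$. Whenever a recursive call is about to read a letter, the stack and the word read so far form a chain: frame $i$ has completed $j_i$ rounds, in which $w_i$ was read.

**Lemma 8 (reversal).** For each $t\le T$, the chains of height $t$ have total weight at most $X$.

*Proof.* Define a procedure Walk$(v)$ with a state $(z,c)$, initially $(v,0)$. While $c<t$, it executes round $c$ of Alive at $z$.

* If the round does not kill $z$, the state becomes $(z,c+1)$.
* If the round kills $z$ through an arc $z\to u$, then $u$ has just survived $\varphi(c)$ rounds. The state becomes $(u,\varphi(c))$. Call this a *handover*.

The procedure halts when $c=t$.

Given a chain, feed Walk$(v_\ell)$ the word
$$w_\ell\,e_\ell\,w_{\ell-1}\cdots e_1\,w_0.\tag{2}$$
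The pieces are in reverse order, but each piece keeps its internal order. By (E1), the $\pi$-value of this word is the weight of the chain.

We claim that the state after $w_i$ is $(v_i,j_i)$. This is clear for $i=\ell$. Suppose it holds for some $i\ge1$. Since $j_i<t$, the procedure reads $e_i$ and calls Alive$(v_{i-1},\varphi(j_i))$. Since $\varphi(j_i)<j_{i-1}$, this call reads a prefix of $w_{i-1}$ and returns true. A handover occurs, and the rest of $w_{i-1}$ leads to the state $(v_{i-1},j_{i-1})$ with no further handover. This proves the claim. The counter first reaches $t$ at the end of $w_0$, so the procedure halts exactly there.

The run determines the chain. Indeed, $e_\ell,\dots,e_1$ are the first letters of the handover rounds, they cut (2) into the words $w_i$, and the states give the pairs $(v_i,j_i)$.

So chains ending at $v$ map injectively to halting words of Walk$(v)$ that contain a handover. These words form a prefix-free set, and each has a prefix on which Alive$(v,T)$ returns false. Their total $\pi$-value is therefore at most $d_v$. Sum over $v$. ∎

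A **test** of $v$ runs Alive$(v,T)$ for at most $N$ letters. It *passes* if the procedure returns true within this limit, and *fails* otherwise. Its *transcript* is the word it reads. Let $p_v$ be its probability of passing, so that $p_v\le1-d_v$.

**Corollary 9.**

(a) $\displaystyle\sum_v\sum_{e:v\to u}\pi(S_v,e,U_u)\le X$.

(b) $\displaystyle\sum_v(1-p_v)\le X/(1-\xi)$.

*Proof.* (a) Decompose each word of $U_u$ according to the stack. The terms of the sum become weights of distinct chains of height $T$.

(b) Each letter read by a recursive call below Alive$(v,T)$ is preceded by a chain of height less than $T$. So the expected number of such letters, summed over $v$, is at most $TX$. A test that is cut off has read at least $N-T$ of them. Hence
$$\sum_v(1-p_v)\le X+\frac{TX}{N-T}=\frac X{1-\xi}.\qquad∎$$

## 4. An estimator with additive error

**Proposition 10.** Given $m\ge2\xi^{-6}$, one pass over $H$ with $2^{\operatorname{poly}(1/\xi)}\log^2(n+h)$ bits suffices to compute $Z\ge0$ with
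$$\mathbb E(\tau(H)-Z)_+=O(\xi h),\qquad \mathbb E(Z-2\nu(G))_+=O(\xi h),\qquad \mathbb EZ=O(\xi^{-10}\nu(G)).$$

Set
$$r=\xi^{-1},\qquad k=\xi^{-2},\qquad R=\xi^{-11},\qquad D=\xi^{-19},\qquad K=\xi^{-33}.$$
Split the stream into three consecutive parts: a *collection interval* of $m-2kN$ positions, a *gap* of $kN$ positions, and $k$ *blocks* of $N$ positions each. Note that $kN=\Theta(\xi^3m)$. Let $F$ be the multigraph formed by the collection interval.

### 4.1 The quantity we estimate

Let $c(v)$ be the number of blocks in which a test of $v$, started at the beginning of the block, passes. For $r\le s\le k$, put $A_s=\{v:c(v)\ge s\}$, and write $A=A_r$.

Let $M_s$ be the greedy maximal matching of $F[A_s]$ obtained by scanning its edges **from last to first**. Then
$$C_s=(V\setminus A_s)\cup V(M_s)$$
is a vertex cover of $F$. Let $Z^*$ be the average of $|C_s|$ over $s=r,\dots,k$.

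**Lemma 11.** Both $\mathbb E(\tau(H)-Z^*)_+$ and $\mathbb E(Z^*-2\nu(G))_+$ are $O(\xi h)$.

*Proof.* The first bound follows from $Z^*\ge\tau(F)$ and Lemma 4.

For the second, let $\eta=\sum_v|c(v)/k-p_v|$. By Lemma 5,
$$\mathbb E\eta\le h\sqrt{1/k+N/m}=O(\xi h).$$
Put $y=\frac1k\sum_{s=r}^k\mathbf 1_{M_s}$. Since $r/k=\xi$, Corollary 9(b) and Lemma 6 give
$$Z^*\le\sum_v\Big(1-\frac{c(v)}k\Big)+2|y|+\xi h\le2|x|+2|y|+\eta+O(\xi h).\tag{3}$$

We have $x(v)\le1-p_v$ and $y(v)\le c(v)/k$. So we can decrease $y$ to a vector $y'\ge0$, losing total weight at most $\eta$, such that $z=x+y'$ is a fractional matching of $H$. It is then also a fractional matching of $G$.

Let $U\subseteq V(G)$ have odd size $b\ge3$. Then $z(E(U))\le b/2$. Moreover, $G$ is simple, $x_e\le\xi^6$, and $y'$ is dominated by a convex combination of matchings of $G$. Hence also
$$z(E(U))\le\frac{b-1}2+\xi^6\binom b2.$$
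Use the first bound if $b>1/\xi$ and the second otherwise. In both cases, $z(E(U))\le(1+\xi)(b-1)/2$.

By Edmonds' theorem, $|z|/(1+\xi)\le\nu(G)$. Since $|z|\le h/2$, it follows that $2|z|\le2\nu(G)+\xi h$. Now (3) gives $Z^*\le2\nu(G)+3\eta+O(\xi h)$. ∎

### 4.2 Collecting a disc with evictions

Consider an arc $v\to u$ at position $i$ of the collection interval. Its **filter** runs $k$ tests of $u$ back to back, starting at position $i+1$. If all of them fail, the arc is *rejected* when the last one ends. Otherwise it is *accepted*. Because of the gap, every filter ends before the blocks begin.

Filters are deterministic functions of the stream. They are therefore defined for all arcs, whether or not the algorithm runs them.

> **Probe$(v_0,s)$.** Maintain a tree whose root is labeled $(v_0,0)$.
> 1. When position $j$ of the collection interval arrives, consider every node $(v,i)$ that has depth less than $R$ and currently has fewer than $K$ children. If the edge gives an arc $v\to u$, give that node a child $(u,j)$ and start the filter of the arc.
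> 2. Run all filters in parallel. When one rejects, delete the corresponding child and its subtree.
> 3. During the blocks, compute $c(v)$ for every vertex in the tree.
> 4. Evaluate the tree bottom-up. A node $(v,i)$ has value $1$ if $v\in A_s$ and no child has value $1$. Otherwise it has value $0$. Return the value of the root.

The tree has at most $2K^R$ nodes at all times, and each needs one recursion stack. So a probe uses $2^{\operatorname{poly}(1/\xi)}\log^2(n+h)$ bits.

For a position $j$ of the collection interval, let $L_v(j)$ count the arcs leaving $v$ that arrived before $j$ and have not been rejected by the end of position $j-1$. Call an arc $v\to u$ of $F[A]$ at position $j$ **good** if it is accepted and $L_v(j)<K$. Call the other arcs of $F[A]$ **bad**.

In the final tree, a node $(v,i)$ of depth less than $R$ has a child for every good arc leaving $v$ after position $i$. Each of its children comes from some arc of $F$ leaving $v$ after position $i$.

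**Lemma 12.** In expectation, $F[A]$ has $O(\xi^{-10}X)$ arcs and $O(\xi X)$ bad arcs.

*Proof.* **Degrees.** For $v\in A$, let $\Delta_v$ count the arcs from $v$ to $A$ that lie outside the blocks. For $v\notin A$, let $\Delta_v=0$. These numbers are determined by the contents of the blocks.

Since $r\ge3$, any two or three vertices of $A$, with repetitions allowed, can be assigned distinct blocks in which they pass. Take a union bound over these blocks and sum over the positions of the arcs. By (E1) and Lemma 7,
$$\mathbb E\sum_v\Delta_v\le k^2m\sum_v\pi(S_v,Q_v)=O(\xi^{-10}X),\tag{4}$$
$$\mathbb E\sum_v\Delta_v(\Delta_v-1)\le k^3m^2\sum_v\pi(S_v,Q_v,Q_v)=O(\xi^{-18}X).\tag{5}$$
Inequality (4) proves the first claim.

**Rejections.** Fix an arc $e:v\to u$, a position $i$ in the collection interval, and a block. Let $\mathcal E_i$ be the event that $e$ is at position $i$ and $v$ passes in that block.

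Consider $2k-1$ tests of $u$: the $k$ tests of the filter and the tests in the other $k-1$ blocks. Prescribe transcripts $w_1,\dots,w_{2k-1}$ for them and a passing transcript $w$ for $v$. By (E1), the probability that these transcripts occur with $e$ at position $i$ is
$$\pi(e\,w\,w_1\cdots w_{2k-1}).\tag{6}$$
This is symmetric in $w_1,\dots,w_{2k-1}$ and independent of $i$.

The probability that $\mathcal E_i$ holds and at least one of these tests passes is at most $2k\,\pi(S_v,e,S_u)$. Given $\mathcal E_i$ and that exactly $a$ of them pass, symmetry shows that all filter tests fail with probability at most $2^{-a}$. If $u\in A$, then $a\ge r-1$.

Sum over arcs, positions and blocks. The expected number of rejected arcs of $F[A]$ is at most
$$mk\cdot2k\cdot2^{1-r}\sum_v\pi(S_v,Q_v)=O(\xi^{-10}2^{-1/\xi}X)=O(\xi X).$$

**Loads.** Fix $j$. An arc at position $i<j$ that counts toward $L_v(j)$ is either eventually accepted, or its filter reads more than $j-1-i$ letters. The first case satisfies
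$$\Pr[\mathcal E_i,\ e\text{ is accepted}]\le k\,\pi(S_v,e,S_u).$$
For the second, let $\Lambda_i$ be the number of letters the filter reads. By (6), $\Pr[\mathcal E_i,\Lambda_i>a]$ does not depend on $i$. On $\mathcal E_i$, the $k$ transcripts of the filter are also identically distributed. Therefore
$$\sum_{i<j}\Pr[\mathcal E_i,\ \Lambda_i>j-1-i]\le\mathbb E[\Lambda_1\mathbf 1_{\mathcal E_1}]\le k\,\pi(S_v,e,U_u).$$
The last step counts each letter of the first transcript by the word of $U_u$ that precedes it.

Sum over arcs and blocks, and apply Lemma 7 and Corollary 9(a):
$$\mathbb E\sum_{v\in A}L_v(j)\le k^2\Big(\frac{mX}T+X\Big)=O(\xi^{-10}X).\tag{7}$$

**Overflows.** By (5), the expected number of arcs of $F[A]$ leaving vertices with $\Delta_v>D$ is $O(\xi^{-18}X/D)=O(\xi X)$.

For the other vertices, condition on the blocks and on all positions before $j$. This determines $A$, every $\Delta_v$, and every $L_v(j)$. The edge at position $j$ is uniform among at least $kN$ unrevealed edges. If $v\in A$ and $\Delta_v\le D$, this edge gives an arc from $v$ to $A$ with probability at most $D/(kN)$.

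By (7) and Markov's inequality, the expected number of such arcs that arrive while $L_v(j)\ge K$ is at most
$$m\cdot\frac D{kN}\cdot\frac{O(\xi^{-10}X)}K=O(\xi^{-3-19-10+33}X)=O(\xi X).\qquad∎$$

The next lemma is deterministic. It shows that errors from missing arcs and from truncation do not multiply.

**Lemma 13.** Fix the stream and $s$. Suppose $F[A]$ has $a$ arcs, of which $b$ are bad. Then Probe$(v,s)$ differs from $\mathbf 1[v\notin C_s]$ for at most $b+2a/R$ vertices $v$.

*Proof.* Nodes whose vertex is outside $A_s$ have value $0$. They are correct as roots and do not affect their parents. So consider only the vertices and arcs of $F[A_s]$.

Let $f(v,i)=1$ if no edge of $M_s$ after position $i$ contains $v$, and let $f(v,i)=0$ otherwise. Then $f(v,0)=\mathbf 1[v\notin C_s]$. Because the greedy scan runs backward,
$$f(v,i)=\prod_{v\to u\text{ at }j>i}(1-f(u,j)).$$
Define $f_0^+=1$, $f_0^-=0$, and
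$$f_{d+1}^+(v,i)=\prod_{\text{good }v\to u\text{ at }j>i}(1-f_d^-(u,j)),$$
$$f_{d+1}^-(v,i)=\prod_{v\to u\text{ at }j>i}(1-f_d^+(u,j)).$$
Induction on $d$ gives three facts:

* $f_d^+$ is nonincreasing in $d$, and $f_d^-$ is nondecreasing in $d$.
* $f_d^-\le f\le f_d^+$.
* The value of any node $(v,i)$ at depth $R-d$ of a final tree lies between $f_d^-(v,i)$ and $f_d^+(v,i)$.

So the number of errors is at most $\Gamma_R$, where $\Gamma_d=\sum_v(f_d^+-f_d^-)(v,0)$ is nonincreasing in $d$.

Telescoping the two products gives
$$1-f_{d+1}^+(v,0)=\sum_{\text{good }v\to u\text{ at }j}f_{d+1}^+(v,j)\,f_d^-(u,j),$$
$$1-f_{d+1}^-(v,0)=\sum_{v\to u\text{ at }j}f_{d+1}^-(v,j)\,f_d^+(u,j).$$
Sum both identities over $v$, reverse every arc in the second, and subtract the first. With sums over all arcs $v\to u$ and their positions $j$, this gives
$$\begin{aligned}\Gamma_{d+1}&\le b+\sum\big[f_d^+(v,j)f_{d+1}^-(u,j)-f_{d+1}^+(v,j)f_d^-(u,j)\big]\\&\le b+\sum\big[(f_d^+-f_{d+1}^+)(v,j)+(f_{d+1}^--f_d^-)(u,j)\big].\end{aligned}$$
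Summing over $d=0,\dots,R-1$ yields $R\,\Gamma_R\le Rb+2a$. ∎

*Proof of Proposition 10.* Run $k$ probes in parallel, with independent uniform pairs $(v,s)\in V\times\{r,\dots,k\}$. Let $Z$ be $h$ times the fraction of probes that return $0$.

Given the stream, $Z$ has standard deviation at most $h/\sqrt k=\xi h$. By Lemma 13, its conditional mean is within $b+2a/R$ of $Z^*$. By Lemma 12 and $X\le h$, we get $\mathbb E|Z-Z^*|=O(\xi h)$. Lemma 11 now gives the first two bounds.

A probe returns $0$ only if $c(v)<k$ or some arc of $F[A]$ leaves $v$. Hence
$$\mathbb EZ\le k\sum_v(1-p_v)+O(\xi^{-10}X)=O(\xi^{-10}\nu(G)).\qquad∎$$

## 5. Proof of Theorem 1

Write $\nu=\nu(G)$ and $\tau=\tau(G)$. Let $\delta$ be a sufficiently small constant multiple of $\varepsilon$, rounded so that $1/\delta$ is an integer. It suffices to obtain
$$(1-O(\delta))\tau\le Z\le(2+O(\delta))\nu,\tag{8}$$
and then rescale $Z$. Streams shorter than a suitable $\operatorname{poly}(1/\delta)$ bound are stored and solved exactly. We first assume that $m$ is known.

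**Hashing.** For a power of two $h$, map $V(G)$ to $[h]$ by a pairwise independent hash function. Let $Z_h$ be the output of Proposition 10 on the resulting multigraph $H$.

Let $U$ be the vertex set that Lemma 3 gives for $G$. In expectation, at most $4\tau^2/h$ vertices of $U$ collide with another vertex of $U$. The graph induced by the remaining vertices of $U$ embeds in $H$. Thus $\mathbb E(\tau-\tau(H))_+\le4\tau^2/h$. The error $\mathrm{err}_h=(\tau-Z_h)_++(Z_h-2\nu)_+$ therefore satisfies
$$\mathbb E\,\mathrm{err}_h\le4\tau^2/h+O(\xi h).\tag{9}$$
It remains to choose $h$.

**Choosing $h$ without [4].** Take $\xi=\delta^2$. Compute $Z_h$ in parallel for all powers of two $h\le4n/\delta$. Output $Z_h$ for the largest $h$ with $Z_h\ge\delta h$, or $0$ if there is none.

Let $h_0$ be the power of two in $(\tau/(4\delta),\,\tau/(2\delta)]$. By (9) and Markov's inequality, with probability at least $0.99$ the four scales $h_0,2h_0,4h_0,8h_0$ all have error $O(\delta\tau)$. In that case they all satisfy (8), and $Z_{h_0}\ge\tau/2\ge\delta h_0$.

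For $h\ge16h_0$ we have $\delta h/2\ge2\nu$. The last two bounds of Proposition 10 give
$$\Pr[Z_h\ge\delta h]=O\Big(\min\Big\{\frac\xi\delta,\ \frac{\xi^{-10}\tau}{\delta h}\Big\}\Big).$$
These probabilities sum to $O((\xi/\delta)\log(1/\xi))\le0.01$. So with probability at least $0.98$, one of the four scales is selected and (8) holds. The space is $2^{\operatorname{poly}(1/\varepsilon)}\log^3n$.

**Choosing $h$ with [4].** Theorem 1.1 of [4] gives an absolute constant $C_0$ and a one-pass algorithm using $O(\log^2n)$ bits. On a random-order stream of any simple $n$-vertex graph $G_0$, it outputs a value in $[\nu(G_0)/C_0,\nu(G_0)]$ with probability at least $2/3$.

Run this algorithm on each of $q$ consecutive initial segments of length $\lceil\delta^3m\rceil$, where $q$ is a large odd constant. Let $\tilde\nu$ be the median output.

The number of edges of a fixed maximum matching in one segment is hypergeometric, with mean at least $\delta^3\nu$ and variance at most its mean. So with probability at least $0.99$, every segment has matching number $\Omega(\delta^3\nu)$. This follows from Chebyshev's inequality when $\delta^3\nu\ge400q$, and otherwise from the segments being nonempty. Given the edge sets of the segments, the $q$ runs are independent. Hence, for an absolute constant $c>0$, with probability at least $0.98$,
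$$c\delta^3\nu\le\tilde\nu\le\nu.$$

Given the segments, the rest of the stream is a random-order stream of the remaining graph $G'$. By Lemma 4 and Markov's inequality, $\tau(G')\ge(1-O(\delta))\tau$ with probability at least $0.99$.

Run a single scale on $G'$, with $\xi=\delta^5$ and with $h$ the least power of two that is at least $\tilde\nu/(c\delta^4)$. When $\tilde\nu$ is in the range above, $\nu/\delta\le h=O(\nu/\delta^4)$. Then (9), applied to $G'$, bounds the expected error by $O(\delta\nu)$. So (8) holds with probability at least $0.96$, in space $2^{\operatorname{poly}(1/\varepsilon)}\log^2n$.

**Unknown $m$.** For every integer $a=\lceil(1+\delta^3)^i\rceil$ above a suitable $\operatorname{poly}(1/\delta)$ bound, run the known-length algorithm on positions $\lceil\delta^3a\rceil+1,\dots,a$. Only $O(\delta^{-3}\log(1/\delta))$ runs are active at any time. Return the output of the last run that finishes.

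The choice of this run depends only on $m$. Its input is a random-order stream of $G$ with a uniformly random $O(\delta^3)$ fraction of the edges deleted. The deletion does not increase $\nu$. By Lemma 4, with probability at least $0.99$ it decreases $\tau$ by only $O(\delta\tau)$. Thus (8) holds with probability at least $9/10$. ∎

## 6. Proof of Theorem 2

As in [5], we compare a random graph with a random bipartite graph. We follow the memory state one step at a time using relative entropy, as in streaming switching arguments [13].

Assume $n$ is even, adding an isolated vertex for odd $n$. Put $\lambda=\lceil64/\varepsilon^2\rceil$ and $m=\lambda n$. The stream consists of $m$ distinct uniformly random elements of a set $\Omega$ of vertex pairs, in random order. There are two cases.

* **General case.** $\Omega$ is the set of all $P=\binom n2$ pairs.
* **Bipartite case.** $\Omega=\{uv:\sigma_u\ne\sigma_v\}$, for a uniformly random balanced $\sigma\in\{\pm1\}^n$.

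In the bipartite case, $\tau\le n/2$. In the general case, a fixed set of $\lceil\varepsilon n/4\rceil$ vertices is independent with probability at most $e^{-\varepsilon^2m/32}\le e^{-2n}$. So with probability $1-o(1)$,
$$\tau>(1-\varepsilon/4)n>(2-\varepsilon)n/2.$$

An algorithm as in the theorem therefore distinguishes the two cases with advantage $1/3-o(1)$. Suppose it uses $S$ bits. Fix its coins so as to preserve the advantage, and extend its transitions arbitrarily to all combinations of state and edge.

Consider either case. Let $Y_i$ be the state after $i$ edges, and let $Y_i'$ be the state after $i$ independent uniform pairs. The chain rule, data processing, and $\mathrm{KL}\le\chi^2$ give
$$\mathrm{KL}(Y_{i+1}\|Y_{i+1}')\le\mathrm{KL}(Y_i\|Y_i')+\mathbb E\,\frac1P\sum_e\big(P\cdot\Pr[\text{next edge}=e\mid Y_i]-1\big)^2.\tag{10}$$

For a state $y$ of positive probability, let $a_e=\Pr[e\text{ has arrived}\mid Y_i=y]$. In the bipartite case, also let $b_{uv}=\mathbb E[\sigma_u\sigma_v\mid Y_i=y]$. Given $Y_i=y$, the probability that the next edge is $e$ equals
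$$\frac{1-a_e}{P-i}\qquad\text{or}\qquad\frac{(1-b_e)/2-a_e}{n^2/4-i},$$
respectively. Setting $b_e=0$ in the general case, the last term of (10) is
$$O\Big(\frac{\lambda^2+\mathbb E\sum_ea_e^2+\mathbb E\sum_eb_e^2}{n^2}\Big).\tag{11}$$

**Bounding the $a_e$.** Fix $y$, and put $\Lambda=\sum_ea_e\mathbf 1[e\text{ has arrived}]$. Without conditioning on $y$, any $t$ given pairs have all arrived with probability at most $(4\lambda/n)^t$. Since $\sum_ea_e\le m$ and $\exp(a_e)-1\le2a_e$,
$$\mathbb E\exp(\Lambda)\le\prod_e(1+8\lambda a_e/n)\le\exp(8\lambda^2).$$
By Jensen's inequality,
$$\sum_ea_e^2=\mathbb E[\Lambda\mid Y_i=y]\le8\lambda^2+\ln\frac1{\Pr[Y_i=y]}.$$
Averaging over $y$ gives $\mathbb E\sum_ea_e^2\le8\lambda^2+S$.

**Bounding the $b_e$.** Put $t=S+4\log_2n$, and suppose $\Pr[Y_i=y]\ge2^{-S}/n^2$. At least a $1/(n+1)$ fraction of the cube is balanced. So the conditional law of $\sigma$ has density at most $2^t$ with respect to the uniform cube.

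Let $\psi(\sigma)=\sum_{uv}b_{uv}\sigma_u\sigma_v$ and $B=\sum_eb_e^2=\|\psi\|_2^2$. Hypercontractivity gives
$$B=\mathbb E[\psi\mid Y_i=y]\le\big(\mathbb E[|\psi|^t\mid Y_i=y]\big)^{1/t}\le2\|\psi\|_t\le2t\sqrt B.$$
Thus $B\le4t^2$. The remaining states have total probability at most $n^{-2}$, and $B\le n^2$ always. Hence $\mathbb E\sum_eb_e^2\le4t^2+1$.

Insert these bounds into (11) and sum (10) over the $m$ steps. In both cases,
$$\mathrm{KL}(Y_m\|Y_m')=O\Big(\frac{\lambda\,(S+\log n+\lambda)^2}n\Big).$$
The law of $Y_m'$ is the same in both cases. By Pinsker's inequality, a constant distinguishing advantage forces this bound to be $\Omega(1)$. Therefore $S=\Omega(\sqrt{n/\lambda})=\Omega(\varepsilon\sqrt n)$. ∎
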